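\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\wk}[1]{{:}#1{:}}
\newcommand{\sg}[1]{\Big\langle #1\Big\rangle_{\mathrm{sG}}}

\title{Operator product expansions to all orders in the sine-Gordon model for all $\beta<8\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove operator product expansions (OPEs) for the massless sine-Gordon model in the whole subcritical range $\beta<8\pi$ and at every real coupling. The expansions hold to all orders and for any number of merging fields. Each field, merging or spectator, may be any product of derivative fields and a vertex field. The coefficients are local and independent of the domain, and for nonnegative coupling the estimates are uniform in the volume. This extends a theorem of Karrila, Virtanen and Webb on the singular terms for two derivative fields at $\beta<4\pi$. We also show that their formulas acquire new singular terms exactly when $\beta\geq4\pi$.
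\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

We begin with background on OPEs and on the model. We then state the general expansion, Theorem \ref{th:main}, and its explicit form for derivative fields, Theorem \ref{th:der}.

\subsection{The operator product expansion}
Wilson \cite{Wilson} proposed that, inside correlation functions, a product of local fields at nearby points can be replaced by a series of local fields at one point. Order by order in perturbation theory this can be proved with flow equations; see \cite{KK,HK} for the $\varphi^4_4$ model. For a conformal field theory with a relevant perturbation, physicists expect more \cite{Zam,FFLZZ}. The expansion should hold at finite coupling, its coefficients should be series in integer powers of the coupling, and all dependence on the large scales should enter through the correlation functions of the resulting local fields. We prove this, in the sense of asymptotic series, for the sine-Gordon model.

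\subsection{The sine-Gordon model}
Let $\Omega\subset\R^2=\C$ be a bounded domain with smooth boundary, let $\mu\in\R$, and let $\psi\in C_c^\infty(\Omega)$ be real. Put
\[
g=\mu\psi,\qquad \delta=2-\frac{\beta}{4\pi},
\]
so that $\beta<8\pi$ means $\delta>0$. Let $\varphi_T$ be the Dirichlet Gaussian free field (GFF) on $\Omega$ with the length scales below $e^{-T}$ removed, as defined in Section \ref{sec:dec}. The regularized model is
\begin{equation}\label{eq:model}
d\P_T=\frac{e^{V_T(\varphi_T)}}{Z_T(g)}\,d\P,\qquad V_T(\phi)=\int d^2x\,g(x)e^{\frac{\beta}{4\pi}T}\cos(\sqrt\beta\phi(x)),
\end{equation}
where $Z_T(g)$ is the normalizing constant. We write $\E_T$ for the expectation.

For $\beta<4\pi$ the limit $T\to\infty$ is absolutely continuous with respect to the GFF \cite{Frohlich}. Between $4\pi$ and $8\pi$ the partition function passes through infinitely many thresholds of divergence. Stability bounds and constructions in this range are given in \cite{NRS,DH,Pelaic,Meyer,BRV}. In particular, Bonnefont, Rajam\"aki and Vargas \cite{BRV} construct the measure for all $\beta<8\pi$ and weights $g$ of one sign. They defer correlation functions to later work.

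Less is known about local fields. Karrila, Virtanen and Webb \cite[Theorem 1.1]{KVW} found the singular terms in the OPEs of $\partial\varphi$ and $\bar\partial\varphi$, for $\beta<4\pi$ and spectators $e^{i\varphi(f)}$. They asked for an extension to vertex fields, to all orders and to all $\beta$. Related composite fields were constructed for $\beta<4\pi$ in \cite{FC}, and at $\beta=4\pi$ there is the free fermion description of \cite{BW}. For the massive model with $\beta<6\pi$, Gubinelli and Paulovics \cite{GP} construct powers of $\varphi$, derivatives of $\varphi$, and vertex fields with $|\mathrm{Re}\,\alpha|<4\pi/\sqrt\beta$. They prove that the correlation functions are smooth at distinct points.

\subsection{The main results}
For $a=(a',a'')\in\mathbb N_0^2$, write $\partial^a=\partial^{a'}\bar\partial^{a''}$ and $x^a=x^{a'}\bar x^{a''}$. A \emph{monomial} and its \emph{dimension} are
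\[
B=e^{i\alpha\varphi}\prod_{j=1}^p\partial^{a_j}\varphi\quad(\alpha\in\R,\ p\ge0,\ |a_j|\geq1),\qquad \Delta_B=\frac{\alpha^2}{4\pi}+\sum_j|a_j|.
\]
We call $\alpha$ the \emph{charge} of $B$. The Wick ordered version of $B$, evaluated on $\varphi_T$ at $x$, is denoted by $\wk B_T(x)$; see Section \ref{sec:free}.

The coupling enters through its derivatives $z_a(x)=\partial^ag(x)$. For a finitely supported $J:\mathbb N_0^2\to\mathbb N_0$, set
\[
z^J=\prod_az_a^{J(a)},\qquad n_J=\sum_aJ(a),\qquad |J|=\sum_aJ(a)(\delta+|a|).
\]
Given fields of total charge $\alpha$, sums over pairs $(J,A)$ will always be restricted to monomials $A$ whose charge is $\alpha$ plus a sum of $n_J$ terms $\pm\sqrt\beta$. Since $\delta>0$, only finitely many such pairs have $|J|+\Delta_A\leq D$.

\begin{theorem}\label{th:main}
Let $\beta\in(0,8\pi)$. There are numbers $b^J_{B,A}(T)$ and, for each tuple of monomials $\mathbf B=(B_1,\dots,B_n)$, polynomials $\tau\mapsto c^J_{\mathbf B,A}(\xi,\tau)$ depending continuously on distinct points $\xi_1,\dots,\xi_n\in\C$, such that the following holds for all $\Omega,\mu,\psi$ and all real $f\in C_c^\infty(\Omega)$.
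\begin{enumerate}
\item Define the renormalized fields
\begin{equation}\label{eq:ren}
[B]_T(x)=\wk B_T(x)+\sum_{J\neq0,\ |J|+\Delta_A\leq\Delta_B}b^J_{B,A}(T)\,z^J(x)\,\wk A_T(x).
\end{equation}
The limits
\[
\sg{\prod_{i=1}^n[B_i](x_i)\,e^{i\varphi(f)}}=\lim_{T\to\infty}\E_T\Big[\prod_{i=1}^n[B_i]_T(x_i)\,e^{i\varphi_T(f)}\Big]
\]
exist locally uniformly in distinct points $x_i\in\Omega$, and are continuous.
\item Let $\O=e^{i\varphi(f)}\prod_j[B'_j](u_j)$, with finitely many monomials $B'_j$ and distinct points $y,u_j\in\Omega$. Let $\Delta_{\mathbf B}=\sum_i\Delta_{B_i}$. For every $D\geq0$ there is $\eta>0$ such that, as $r\to0$,
\begin{align}\label{eq:ope}
\sg{\prod_{i=1}^n[B_i](y+r\xi_i)\,\O}&=\sum_{|J|+\Delta_A\leq D}r^{|J|+\Delta_A-\Delta_{\mathbf B}}\,c^J_{\mathbf B,A}(\xi,\log r^{-1})\,z^J(y)\sg{[A](y)\O}\\
&\quad+O(r^{D-\Delta_{\mathbf B}+\eta}),\notag
\end{align}
locally uniformly in $y$, the $u_j$ and $\xi$.
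\item Suppose that $g\geq0$. Then the local bounds on the correlation functions and the error in \eqref{eq:ope} depend on $\Omega$ and $g$ only through upper bounds on the norms $\|\partial^ag\|_\infty$ and a lower bound on the distance from $\partial\Omega$ to the points and to the supports of $f$ and $g$.
\end{enumerate}
\end{theorem}

Write $[\cos]=\frac12([e^{i\sqrt\beta\varphi}]+[e^{-i\sqrt\beta\varphi}])$. Identities between fields in the next theorem are meant inside correlation functions with any $\O$ as above.

\begin{theorem}\label{th:der}
Let $\beta\in(0,8\pi)$. The fields $\partial\varphi$ and $\bar\partial\varphi$ have no counterterms in \eqref{eq:ren}, and the counterterm of $[\cos]$ is a polynomial in $g(x)$, which vanishes for $\beta<4\pi$. With $w=x-y$, $r=|w|$ and $\tau=\log r^{-1}$, as $x\to y$,
\begin{align}
\partial\varphi(x)\partial\varphi(y)&=-\frac1{4\pi w^2}+\frac{\cS_1}{w^2}+\frac{\beta}{16\pi}\frac{\bar w}{w}\,g(y)[\cos](y)+[(\partial\varphi)^2](y)+o(1),\label{eq:d1}\\
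\partial\varphi(x)\bar\partial\varphi(y)&=\frac{\cS_2}{r^2}-\frac{\beta}{8\pi}(\tau+c_0)\,g(y)[\cos](y)+[\partial\varphi\bar\partial\varphi](y)+o(1).\label{eq:d2}
\end{align}
Here $c_0$ is a constant and, with $g$ and its derivatives evaluated at $y$,
\[
\cS_j=\sum_{1\leq l\leq1/\delta}P_{j,l}\,g^{2l}r^{2l\delta}+\sum_{1\leq l\leq1/(2\delta)}g^{2l-1}r^{2l\delta}\big(Q_{j,l}\,w\,\partial g+Q'_{j,l}\,\bar w\,\bar\partial g\big).
\]
The coefficients $P,Q,Q'$ are polynomials in $\tau$, independent of $\Omega,g,\O$. They are constants unless $l\delta=1$ (for $P$) or $2l\delta=1$ (for $Q,Q'$). Moreover,
\begin{align*}
P_{1,1}&=\frac{\beta}{32\,\delta(1-\delta)},&P_{2,1}&=-\frac{\beta}{32(1-\delta)^2}&&\text{if }4\pi<\beta<8\pi,\\
P_{1,1}&=\frac\pi4\tau+O(1),&P_{2,1}&=-\frac\pi4\tau^2+O(\tau)&&\text{if }\beta=4\pi.
\end{align*}
The expansion of $\bar\partial\varphi(x)\bar\partial\varphi(y)$ is the complex conjugate of \eqref{eq:d1}.
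\end{theorem}

\begin{remark}
A few comments on the scope of these results are in order.
\begin{enumerate}
\item For $\beta<4\pi$ the sums $\cS_j$ are empty and our correlation functions agree with those of \cite{KVW} (Appendix \ref{app:agree}). We thus recover \cite[Theorem 1.1]{KVW} and identify the limits in it. For $\beta\geq4\pi$, $g(y)\neq0$ and $\O=1$, none of those three limits exists.
\item Part (3) gives the OPE in infinite volume. Take $\mu>0$, let $\psi\geq0$ equal $1$ near the origin, and replace $(\Omega,\psi)$ by $(j\Omega,\psi(\cdot/j))$. The correlation functions stay locally bounded as $j\to\infty$. Every pointwise limit point of them satisfies \eqref{eq:ope}, with $z_0=\mu$ and all other $z_a$ equal to zero.
\item In this generality the series need not converge. Already for $\mu=0$, the expansion of $\langle\partial\varphi(x)e^{i\varphi(f)}\rangle$ is a multiple of the Taylor series of $\partial(-\Delta_\Omega)^{-1}f$, which can diverge. We do not address convergence when $f$ and $g$ are analytic near $y$. Nor do we prove uniqueness of the infinite volume limit, or compare different regularizations for $\beta\geq4\pi$.
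\end{enumerate}
\end{remark}

The proof combines perturbation theory of finite order with one nonperturbative estimate. Section \ref{sec:gff} treats the free field. Section \ref{sec:pert} solves the Polchinski equation \cite{Pol,BK} order by order and proves a formal OPE, in the spirit of \cite{KK}. Section \ref{sec:sg} shows that perturbation theory of order $N$ describes the true measure at scale $e^{-t}$ up to an error $e^{-N\delta t}$. As $N$ is arbitrary, this suffices for fields of any dimension, and the theorems follow in Section \ref{sec:proof}.

Several ingredients come from earlier work. Truncated potentials are combined with Girsanov's theorem in \cite{LRV,Meyer,BRV}, and the last two papers use the symmetry $\varphi\to-\varphi$ to control perturbation theory up to $8\pi$. The backward equation \eqref{eq:bsde} is from \cite{GM}, and the description of observables by approximate martingales is from \cite{GP}. Large fields are controlled by the positivity of the Coulomb gas weights, as in the correlation inequalities of Fr\"ohlich and Park \cite{FP}. We prove the versions that we need.

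\section{The GFF and its local functionals}\label{sec:gff}

This section fixes the regularization and a class of functionals of the field. Its main result, Lemma \ref{le:spec}, expands any such functional into Wick monomials.

\subsection{A finite range decomposition}\label{sec:dec}
We follow \cite{Bau}. Fix an even Schwartz function $\chi\geq0$ on $\R$ that is nonincreasing on $[0,\infty)$, has Fourier transform supported in some interval $[-\rho,\rho]$, and satisfies $\int_0^\infty s\chi(s)\,ds=1$. One can take a multiple of $\int_s^\infty u\,\theta(u)^2du$, with $\theta$ real and even and $\hat\theta\in C_c^\infty$.

The kernel $k$ of $\chi(\sqrt{-\Delta})$ on $\R^2$ is smooth, radial and supported in $\{|x|\le\rho\}$, and $k(0)=1/2\pi$. With $k_t=k(e^t\cdot)$,
\[
\Gamma(x):=\int_0^\infty k_t(x)\,dt=\frac1{2\pi}\log|x|^{-1}+\gamma(x),\qquad\gamma\in C^\infty(\R^2).
\]
Replacing $\chi$ by $a^2\chi(a\,\cdot)$ for a suitable $a>0$, we arrange that $\gamma(0)=0$. All constants below may depend on $\beta$ and $\chi$.

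Under $\P$, let $(\varphi_t)_{t\geq0}$ be the centered Gaussian process of smooth fields on $\Omega$ with independent increments such that $\varphi_t$ has covariance $\int_{-\infty}^te^{-2u}\chi(e^{-u}\sqrt{-\Delta_\Omega})\,du$. Let $(\cF_t)$ be its filtration. Its limit is the GFF, with covariance $G_\Omega(x,y)=\frac1{2\pi}\log|x-y|^{-1}+G^{\rm reg}_\Omega(x,y)$. By finite propagation speed for the wave equation, the integrand has kernel $k_u(x-y)$ whenever $\mathrm{dist}(x,\partial\Omega)>\rho e^{-u}$. So on compact sets and for large $t$,
\begin{equation}\label{eq:cov}
\E[\varphi_t(x)\varphi_t(y)]=\frac t{2\pi}-\gamma(e^t(x-y))+G_\Omega^{\rm reg}(x,y),\qquad \frac d{dt}\E[\varphi_t(x)\varphi_t(y)]=k_t(x-y).
\end{equation}

\subsection{Local functionals}
For complex valued $\phi$, let $\|\phi\|_m$ be the $C^m$ norm on the disc $\{|x|\leq m\}$, and let $[\phi]_m=\|\phi-\phi(0)\|_m$. A functional $F$ has \emph{charge} $\alpha\in\R$ if $F(\phi+c)=e^{i\alpha c}F(\phi)$ for constants $c$. Let $\cA$ consist of the finite sums of functionals of definite charge that, for some $m$, are entire on $C^m(\{|x|\leq m\})$ and satisfy
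\[
\|F\|_{m,R}:=\sup_{\|\mathrm{Im}\,\phi\|_m\leq R}\frac{|F(\phi)|}{(1+[\phi]_m)^m}<\infty\qquad\text{for all }R.
\]
A family in $\cA$ is \emph{bounded} if it involves finitely many charges and, for one common $m$, each of these norms is bounded on its charge components. We write $F=O(a)$ if the family $F/a$ is bounded. Convergence in $\cA$ is defined in the same way, with a common $m$. Cauchy's estimates give
\begin{equation}\label{eq:cauchy}
|D^jF(\phi)[h_1,\dots,h_j]|\leq C\|F\|_{m,R+1}(1+[\phi]_m)^m\prod_i\|h_i\|_m\qquad\text{if }\|\mathrm{Im}\,\phi\|_m\leq R.
\end{equation}

Set $\sigma_{t,x}\phi=\phi(x+e^{-t}\cdot)$, so that $F\circ\sigma_{t,x}$ is $F$ placed at $x$ on the scale $e^{-t}$. With $\omega_t$ a Gaussian field of covariance $k_t$, define
\[
\cH F_t=\partial_tF_t+\tfrac12\E\,D^2F_t[\omega_t,\omega_t],\qquad\{F,G\}_t=\E\big[DF[\omega_t]\,DG[\omega_t]\big].
\]
Then
\begin{equation}\label{eq:leib}
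\cH(FG)=F\cH G+G\cH F+\{F,G\}_t.
\end{equation}
The bracket vanishes if $F$ and $G$ depend on the field in sets at distance greater than $\rho e^{-t}$.

For $s\geq0$, let $\zeta_s$ be a Gaussian field with covariance $C_s=\int_{-s}^0k_u\,du=\frac s{2\pi}+\gamma(e^{-s}\cdot)-\gamma$. Define the semigroup
\[
P_sF(\phi)=\E F(\sigma_{s,0}\phi+\zeta_s).
\]
By Duhamel's formula, $\cH(F_t\circ\sigma_{t,x})+S_t\circ\sigma_{t,x}=0$ is equivalent to
\begin{equation}\label{eq:duh}
F_t=P_{s-t}F_s+\int_t^sP_{u-t}S_u\,du\qquad(t\leq s).
\end{equation}

By \eqref{eq:cauchy}, boundedness and convergence in $\cA$ are preserved by products, by $\{\cdot,\cdot\}_0$, and by the maps $F\mapsto F\circ\sigma_{t,x}$ and $P_s$ with bounded parameters. The last two maps are continuously differentiable in their parameters after an increase of $m$. All the families below are built from these operations and from integrals. It\^o's formula, in a Sobolev space of high order, therefore applies to them.

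\subsection{Expansion into Wick monomials}\label{sec:free}
For $X(\phi)=\alpha\phi(0)+\sum_{|a|\ge1}s_a\partial^a\phi(0)$, a finite sum, put $\wk{e^{iX}}=\exp(iX-\frac12X_xX_y\gamma(x-y))$. Here the subscripts show the variable on which $X$ acts. Define $\wk B\in\cA$ by applying $\prod_j(-i\,\partial/\partial s_{a_j})$ at $s=0$, and set
\[
\wk B_T(x)=e^{\Delta_BT}\,\wk B(\sigma_{T,x}\varphi_T).
\]
The functional $\wk B$ is $B$, evaluated at the origin, plus monomials of the same charge and lower dimension. The formula for $C_s$ gives $P_s\wk{e^{iX}}=e^{-\alpha^2s/4\pi}\wk{e^{iX\circ\sigma_{s,0}}}$, and hence
\[
P_s\wk B=e^{-\Delta_Bs}\wk B.
\]

\begin{lemma}\label{le:spec}
There are continuous linear forms $\lambda_A$ on $\cA$, each vanishing on charges other than that of $A$, such that the maps $\Pi_D=\sum_{\Delta_A\leq D}\lambda_A(\cdot)\wk A$ are projections. They commute with $P_s$, with rotations and with $\phi\to-\phi$. For $D\in\R$ and $F$ in a bounded family,
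\[
P_s(1-\Pi_D)F=O(e^{-D^+s})\qquad(s\geq0),
\]
where $D^+$ is the least dimension greater than $D$ among the monomials whose charge occurs in the family.
\end{lemma}

\begin{proof}
We may assume that $F$ has charge $\alpha$. Put $d=\alpha^2/4\pi$. As in \cite{DH}, we make an imaginary shift. The Cameron--Martin formula, continued analytically in the size of the shift, gives
\[
P_sF(\phi)=e^{-ds}e^{i\alpha\phi(0)}F_s\big(\phi(e^{-s}\cdot)-\phi(0)\big),\qquad F_s(h)=\E F\big(h+\zeta_s-\zeta_s(0)+i\alpha(C_s-C_s(0))\big).
\]
The quantity $[C_s]_m$ and all moments of $[\zeta_s]_m$ are bounded in $s$. Thus $F_s=O(1)$.

Fix $p\geq0$. Apply Taylor's formula at $\theta=0$, with remainder of order $p$, to $\theta\mapsto F_s(\phi(\theta\,\cdot)-\phi(0))$, and evaluate at $\theta=e^{-s}$. The $j$th derivative at $0$ is a linear combination, with bounded coefficients, of products $\prod_i\partial^{a_i}\phi(0)$ with $|a_i|\ge1$ and $\sum_i|a_i|=j$. By \eqref{eq:cauchy}, the $p$th derivative on $[0,1]$ is at most $C_R(1+[\phi]_{m+p})^{m+p}$. Hence, for some coefficients $\lambda_A(s)$ that are linear in $F$,
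\begin{equation}\label{eq:tay}
P_sF=\sum_{\Delta_A<d+p}\lambda_A(s)e^{-\Delta_As}\wk A+O(e^{-(d+p)s}),
\end{equation}
where $A$ runs over monomials of charge $\alpha$.

Apply $P_u$ with $u\in[0,1]$ and compare with \eqref{eq:tay} at $s+u$. The $\wk A$ are linearly independent, so $\lambda_A(s+u)-\lambda_A(s)=O(e^{-(d+p-\Delta_A)s})$. Therefore $\lambda_A(s)$ has a limit $\lambda_A(F)$, and \eqref{eq:tay} remains true with this limit in place of $\lambda_A(s)$.

The coefficients of such an expansion are unique. It follows that $\lambda_A(F)$ does not depend on $p$, that $\lambda_A(\wk B)=1_{A=B}$ and $\lambda_A(P_sF)=e^{-\Delta_As}\lambda_A(F)$, and that $\Pi_D$ commutes with the stated symmetries. Taking $d+p=D^+$ gives the bound.
\end{proof}

If $F$ is even in $\phi$, then $\lambda_{\partial\varphi}(F)=\lambda_{\bar\partial\varphi}(F)=0$. The neutral part of $P_s(1-\Pi_0)F$ is then $O(e^{-2s})$. Since $\beta/4\pi=2-\delta<2$, we obtain
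\begin{equation}\label{eq:contr}
e^{2s}P_s(1-\Pi_0)F=O(e^{\delta s})\qquad\text{for even $F=O(1)$ with charges in }\sqrt\beta\,\mathbb Z.
\end{equation}

\section{Perturbation theory and the formal OPE}\label{sec:pert}

We now construct the effective potential, the renormalized fields and their OPE order by order in $g$. We will never sum these series, so constants may depend on the order in any way.

\subsection{The effective potential}
For a continuous function $g$, write $g_{t,x}=e^{-\delta t}\sigma_{t,x}g$. For $\ell\in[0,\infty]$, set $U^1_\ell(g)=g(0)\cos(\sqrt\beta\phi(0))$ and define recursively
\begin{gather*}
L^n_\ell(g)F=\int d^2x\,\{F,\,U^n_\ell(g_{0,x})\circ\sigma_{0,x}\}_0,\qquad \Sigma^n_\ell(g)=\frac12\sum_{j=1}^{n-1}L^j_\ell(g)U^{n-j}_\ell(g),\\
U^n_\ell(g)=\int_0^\ell e^{2u}P_u(1-\Pi_0)\Sigma^n_{\ell-u}(g_{u,0})\,du\qquad(n\geq2).
\end{gather*}
By the finite range of $k$, only a bounded set of $x$ contributes to the first integral.

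\begin{lemma}\label{le:pot}
The functional $U^n_\ell(g)\in\cA$ is even, is covariant under rotations, and has charges that are sums of $n$ terms $\pm\sqrt\beta$. It is given by an $n$-linear map of the restriction of $g$ to a fixed disc. For $g$ bounded by $1$ on that disc, it is $O(1)$ and continuous in $\ell\in[0,\infty]$, uniformly in $g$.
\end{lemma}

\begin{proof}
By induction, $\Sigma^n_\ell$ has all these properties. In particular, $\Sigma^n_{\ell-u}(g_{u,0})=O(e^{-n\delta u})$. By \eqref{eq:contr}, the integrand in $U^n_\ell$ is $O(e^{-(n-1)\delta u})$. This gives the bound, and continuity follows by dominated convergence. The other properties pass from $\Sigma^n$ to $U^n$.
\end{proof}

Say that $\int_E d^2x\,e^{2t}F_x\circ\sigma_{t,x}$ has \emph{density} $O(a)$ on $E$ if $F_x=O(a)$. For compactly supported $g$ and $t\leq T\leq\infty$, define
\[
V^n_t=\int d^2x\,e^{2t}\,U^n_{T-t}(g_{t,x})\circ\sigma_{t,x},\qquad \nu^n_t(g)=\int d^2x\,e^{2t}\lambda_1\big(\Sigma^n_{T-t}(g_{t,x})\big),
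\]
where $\Sigma^1=0$. A change of variables gives
\begin{equation}\label{eq:L}
\{F\circ\sigma_{t,x},V^n_t\}_t=\big(L^n_{T-t}(g_{t,x})F\big)\circ\sigma_{t,x}.
\end{equation}
Together with \eqref{eq:duh}, this shows that $\cH V^n_t+\frac12\sum_{j=1}^{n-1}\{V^j_t,V^{n-j}_t\}_t=\nu^n_t$.

Fix $N$ with $N\delta>2$, and put $v_t=\sum_{n\leq N}V^n_t$ and $\nu_t=\sum_{n\leq N}\nu^n_t$. Then $v_T=V_T$ for finite $T$, and
\begin{equation}\label{eq:pol}
\cH v_t+\tfrac12\{v_t,v_t\}_t=\nu_t+\cE_t,\qquad\cE_t=\frac12\sum_{i,j\leq N<i+j}\{V^i_t,V^j_t\}_t.
\end{equation}
Uniformly in $0\le t\le T$, the functional $v_t$ has density $O(e^{-\delta t})$ and $\cE_t$ has density $O(e^{-N\delta t})$, both on the $Ce^{-t}$-neighborhood of $\mathrm{supp}\,g$. The integral of $\nu_t$ may diverge, but its divergent part does not see the sign of $g$.

\begin{lemma}\label{le:vac}
For real $g\in C_c^\infty$, we have $|\nu_t(g)-\nu_t(|g|)|\leq Ce^{-2\delta t}$ for $0\le t\le T$.
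\end{lemma}

\begin{proof}
Only even $n\geq2$ contribute, since $\Sigma^n$ has no neutral part for odd $n$. The integrand of $\nu^n_t$ at $x$ depends on $g$ in a disc of radius $Ce^{-t}$ around $x$. If $g$ has no zero in this disc, then $|g|=\pm g$ there and the two integrands agree. Otherwise $|g|\leq Ce^{-t}$ on the disc, and both integrands are $O(e^{2t}e^{-n(1+\delta)t})=O(e^{-2\delta t})$.
\end{proof}

\subsection{Renormalized fields}
Treat the $z_a$ as formal variables. Inserting $g(x)=\sum_az_ax^a/a!$ into $\sum_nL^n_\ell(g)$ gives a formal series $\sum_{J\neq0}z^JL^J_\ell$. We call $F_t=\sum_Jz^JF^J_t$, with $F^J_t\in\cA$, a \emph{formal solution} if each $F^J$ satisfies \eqref{eq:duh} with source
\begin{equation}\label{eq:source}
S^J_u=\sum_{0\neq I\leq J}e^{-|I|u}L^I_{T-u}F^{J-I}_u.
\end{equation}

\begin{lemma}\label{le:field}
For each monomial $B$ and each $T\leq\infty$ there is a formal solution $B_t$ on $0\leq t\leq T$, with $B^0_t=e^{\Delta_Bt}\wk B$ and the following properties.
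\begin{enumerate}
\item $B^J_t=O((1+t)^Ce^{(\Delta_B-|J|)t})$ uniformly in $T$. As $T\to\infty$, $B^J_t$ converges to its value for $T=\infty$.
\item For finite $T$, $B^J_T$ is a linear combination of the $\wk A$ with $|J|+\Delta_A\leq\Delta_B$.
\item For $T=\infty$ the solution is defined for all $t\in\R$, and $e^{(|J|-\Delta_B)t}B^J_t$ is a polynomial in $t$.
\end{enumerate}
The construction is covariant under rotations, complex conjugation and $\phi\to-\phi$.
\end{lemma}

\begin{proof}
We use induction on $n_J$. Put $d=\Delta_B-|J|$. The source \eqref{eq:source} is $O((1+u)^Ce^{du})$, and its charges differ from that of $B$ by sums of $n_J$ terms $\pm\sqrt\beta$. Define
\begin{equation}\label{eq:field}
B^J_t=\int_t^TP_{u-t}(1-\Pi_d)S^J_u\,du+\sum_{\Delta_A\leq d}\Big(b_A-\int_0^te^{-\Delta_Au}\lambda_A(S^J_u)\,du\Big)e^{\Delta_At}\wk A,
\end{equation}
with constants $b_A$ independent of $T$. This solves \eqref{eq:duh} and has property (2). Property (1) follows from Lemma \ref{le:spec} and dominated convergence.

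For $T=\infty$, the source is $e^{du}$ times a polynomial, so the first integral is $e^{dt}$ times a polynomial. If $\Delta_A<d$, there is exactly one $b_A$ for which the expression in parentheses is $e^{(d-\Delta_A)t}$ times a polynomial, and we choose it. If $\Delta_A=d$, we take $b_A=0$. This proves (3), and these choices respect the symmetries.
\end{proof}

We define $[B]_T(x)=\sum_Jz^J(x)B^J_T(\sigma_{T,x}\varphi_T)$. By property (2), this has the form \eqref{eq:ren}.

For the actual coupling $g\in C_c^\infty$, let
\[
\cG=\cH+\{v_t,\cdot\}_t,\qquad F_t^{(x)}=\sum_{|J|<N\delta}z^J(x)F^J_t.
\]
Suppose that $F$ is a formal solution with $F^J_t=O(a(t)e^{-|J|t})$ for $|J|<N\delta$, on an interval of times $t\geq0$. Then
\begin{equation}\label{eq:approx}
F^{(x)}_t=O(a(t)),\qquad\cG\big(F^{(x)}_t\circ\sigma_{t,x}\big)=O\big(a(t)e^{-N\delta t}\big)\circ\sigma_{t,x}.
\end{equation}
Indeed, Taylor's formula for $g$ shows that on bounded families
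\[
\sum_{n\leq N}L^n_{T-t}(g_{t,x})=\sum_{0<|I|<N\delta}z^I(x)e^{-|I|t}L^I_{T-t}+O(e^{-N\delta t}).
\]
By \eqref{eq:L} and \eqref{eq:source}, the terms $z^J$ with $|J|<N\delta$ cancel in $\cG(F_t^{(x)}\circ\sigma_{t,x})$. The remaining terms have the stated size.

\subsection{The formal OPE}\label{sec:formal}
Let $T=\infty$ and $r=e^{-\tau}$, and let $\xi$ range over a compact set of configurations of distinct points. Write $z_a[x]=\sum_bz_{a+b}x^b/b!$. Seen from the point $y$, the product of the fields at $y+r\xi_i$ is
\begin{equation}\label{eq:prod}
\prod_{i=1}^n\sum_Jz^J[r\xi_i]\,B^J_{i,t}\circ\sigma_{0,e^tr\xi_i}.
\end{equation}
The coefficient of each $z^J$ in this expression is a finite sum.

Each factor is a formal solution. To see this, note that by \eqref{eq:L}, $F$ is a formal solution exactly when the following holds for every polynomial $g$: the functionals $F^{[l]}_t=\sum_{n_J=l}z^J(x)F^J_t\circ\sigma_{t,x}$ satisfy
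\[
\cH F^{[l]}_t+\sum_{j=1}^l\{F^{[l-j]}_t,V^j_t\}_t=0\qquad\text{for all }l.
\]
The brackets make sense by locality. This equation does not refer to the base point $x$, so it survives re-expansion around another point.

By \eqref{eq:leib} and the finite range of $k$, the product \eqref{eq:prod} satisfies the equation for $z^J$ when $t\geq\tau+s_J$. Here $s_J\ge0$ is independent of $\tau$ and $\xi$, and may be taken nondecreasing in $|J|$. Let $\Phi^J_t$ be the coefficient of $z^J$ in \eqref{eq:prod} for these $t$. Extend it to all smaller $t\in\R$ by \eqref{eq:duh} and \eqref{eq:source}, inductively in $n_J$. This defines a formal solution $\Phi$, which does not depend on the choice of the $s_J$.

\begin{proposition}\label{pr:formal}
There are polynomials $c^I_A=c^I_{\mathbf B,A}(\xi,\tau)$ in $\tau$, continuous in $\xi$, with the following property. For $D\geq0$, let
\[
R_t=\Phi_t-\sum_{|I|+\Delta_A\leq D}r^{|I|+\Delta_A-\Delta_{\mathbf B}}c^I_A\,z^IA_t.
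\]
Then for each $J$ and $s_*$ there is $\eta>0$ such that
\begin{equation}\label{eq:R}
R^J_t=O\big(\tau^Cr^{D+\eta-\Delta_{\mathbf B}}e^{(D+\eta-|J|)t}\big)\qquad(\tau\geq1,\ t\leq\tau+s_*).
\end{equation}
The $c^I_A$ are covariant under the symmetries in Lemma \ref{le:field}.
\end{proposition}

\begin{proof}
Put $\hat\Phi^J_s=r^{\Delta_{\mathbf B}-|J|}\Phi^J_{\tau+s}$, define $\hat R$ in the same way, and put $\hat A^J_s=r^{\Delta_A-|J|}A^J_{\tau+s}$. By the form of \eqref{eq:source}, these are formal solutions in the variable $s$, and $\hat R=\hat\Phi-\sum c^I_Az^I\hat A$. By Lemma \ref{le:field}(3), $\hat A^J_s$ is $e^{(\Delta_A-|J|)s}$ times a polynomial in $\tau+s$. The same lemma and \eqref{eq:prod} show that $\hat\Phi^J_s$ is a polynomial in $\tau$ for $s\geq s_J$, and then \eqref{eq:duh} shows this for all $s$.

We treat the finitely many powers of $\tau$ separately. Since $\hat R^J_s$ is bounded for $s\in[0,s_*]$, it suffices to arrange that
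\begin{equation}\label{eq:Rhat}
\hat R^J_s=O(e^{(d+\eta)s})\quad\text{for }s\leq0,\qquad\text{where }d=D-|J|.
\end{equation}

Suppose that this has been done for all $I\leq J$ with $I\neq J$. Let $F_s$ be the value of $\hat R^J_s$ when all $c^J_A$ are set to zero. Its source satisfies $S_u=O(e^{(d+\eta)u})$ for $u\le0$, and
\[
F_s=P_{-s}F_0+\int_s^0P_{u-s}S_u\,du.
\]
By Lemma \ref{le:spec}, $(1-\Pi_d)F_s=O(e^{(d+\eta')s})$ whenever $0<\eta'<\min(\eta,d^+-d)$. For $\Delta_A\leq d$, define
\[
c^J_A=\lambda_A(F_0)+\int_{-\infty}^0e^{-\Delta_Au}\lambda_A(S_u)\,du.
\]
The integral converges uniformly in $\xi$, and $\lambda_A(F_s)-c^J_Ae^{\Delta_As}=O(e^{(d+\eta)s})$. Since $\hat R^J_s=F_s-\sum_{\Delta_A\leq d}c^J_Ae^{\Delta_As}\wk A$, we get \eqref{eq:Rhat} with $\eta'$ in place of $\eta$.

No other choice of the $c^J_A$ satisfies \eqref{eq:Rhat}. This uniqueness gives the covariance. It also gives independence of $D$, because terms with $|I|+\Delta_A>D$ satisfy \eqref{eq:Rhat} by themselves for small $\eta$.
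\end{proof}

\section{The sine-Gordon model and its correlation functions}\label{sec:sg}

Here we remove the cutoff and compare the measure with perturbation theory. Let $K\subset\Omega$ be a compact neighborhood of the insertion points and of the supports of $f$ and $g$. We consider only times $t\geq t_1$, where $t_1\geq1$ is so large that the densities of $v_t$ and $\cE_t$ vanish off $K$, and \eqref{eq:cov} holds on all the discs of radius $me^{-t}$ centered in $K$ that occur.

\subsection{Gaussian domination}
In this subsection $g$ may be any real continuous function supported in $K$. Put $\kappa_T=Z_T(|g|)/Z_T(g)$.

\begin{lemma}\label{le:dom}
If $Y$ is a real element of the Gaussian Hilbert space of $(\varphi_t)$, then $\E_Te^Y\leq\kappa_Te^{\E Y^2/2}$. Moreover, for $x\in K$ and $a>0$,
\begin{equation}\label{eq:tail}
\P_T\Big(\sup_{t\leq u\leq t+1}[\sigma_{t,x}\varphi_u]_m>a\Big)\leq C\kappa_Te^{-ca^2},
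\end{equation}
where $C,c>0$ depend only on $m$.
\end{lemma}

\begin{proof}
By the Cameron--Martin formula, $\E e^{Y+V_T(\varphi_T)}=e^{\E Y^2/2}\E e^{V_T(\varphi_T+h)}$ for a real function $h$. Expand the last exponential and write each cosine as a sum of two exponentials. Each term is an integral of $\prod_jg(x_j)e^{\pm i\sqrt\beta h(x_j)}$ against a positive multiple of $\E\exp(i\sqrt\beta\sum_j\pm\varphi_T(x_j))>0$. Taking absolute values bounds the series by $Z_T(|g|)$.

It follows that $\E_T|Y|^p\leq\kappa_T(Cp\,\E Y^2)^{p/2}$ for $p\ge1$. Under $\P$, each derivative of $\sigma_{t,x}\varphi_u$ of positive order has bounded variance, by Lemma \ref{le:gauss}(1). Its increment between times $u,u'\in[t,t+1]$ has variance at most $C|u-u'|$. The Sobolev inequality in space and Kolmogorov's continuity estimate in time therefore bound the $p$th moment of the supremum in \eqref{eq:tail} by $\kappa_T(Cp)^{p/2}$, for $p\geq4$. Now use Markov's inequality with $p$ proportional to $a^2$.
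\end{proof}

\subsection{Removing the cutoff}
We return to $g=\mu\psi$.

\begin{proposition}\label{pr:measure}
We have $\sup_T\kappa_T<\infty$. For each $t$, the restriction of $\P_T$ to $\cF_t$ converges in total variation as $T\to\infty$.
\end{proposition}

\begin{proof}
Take $m$ large enough for the densities of $v_t$ and $\cE_t$, and let $|\phi|_t=\sup_{x\in K}[\sigma_{t,x}\phi]_m$. For fixed $\phi$ this is nonincreasing in $t$. We write $\epsilon_s$ for quantities that tend to zero as $s\to\infty$, uniformly in $T\geq s$. Consider the event
\[
G_s=\{|\varphi_s|_s\leq s\}\cap\{|\varphi_t|_t<3t\text{ for all }t\in[s,T]\}.
\]
Summing \eqref{eq:tail} over $O(e^{2t})$ points and over unit time intervals gives $\P_T(G_s^c)\leq\kappa_T\epsilon_s$.

\medskip
\underline{Step 1: The density on $G_s$}. Condition on $\cF_s$, with $|\varphi_s|_s\leq s$. Let $\theta=T\wedge\inf\{t\geq s:|\varphi_t|_t\geq3t\}$. By \eqref{eq:pol} and It\^o's formula,
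\[
\exp\Big(v_t(\varphi_t)-v_s(\varphi_s)-\int_s^t(\nu_u+\cE_u(\varphi_u))\,du\Big)
\]
is the stochastic exponential of $\int_s^tDv_u[d\varphi_u]$. Up to time $\theta$ the quadratic variation is bounded, so the value at $\theta$ is the density of a probability measure $\mathbb Q$.

By Girsanov's theorem, under $\mathbb Q$,
\[
\varphi_t=\varphi_s+\tilde\varphi_t+\int_s^{t\wedge\theta}b_u\,du,\qquad b_u(x)=Dv_u(\varphi_u)[k_u(x-\cdot)],
\]
where $\tilde\varphi$ has the $\P$-law of $\varphi_\cdot-\varphi_s$. Before $\theta$ we have $|b_u|_u\leq Ce^{-\delta u}u^m$. So for large $s$ the drift contributes at most $1$ to $|\varphi_t|_t$. The argument for \eqref{eq:tail} shows that $|\tilde\varphi_t|_t\leq t$ for all $t\geq s$, with probability at least $1-\epsilon_s$. Hence $\mathbb Q(G_s)\geq1-\epsilon_s$.

On $G_s$ we have $\int_s^T|\cE_u|\,du\leq C\int_s^\infty e^{(2-N\delta)u}u^m\,du=\epsilon_s$. Therefore
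\begin{equation}\label{eq:dens}
\E\big[e^{V_T(\varphi_T)}1_{G_s}\mid\cF_s\big]=(1+O(\epsilon_s))\,e^{\int_s^T\nu_u(g)du}\Lambda_s,\qquad\Lambda_s=e^{v_s(\varphi_s)}1_{\{|\varphi_s|_s\leq s\}}.
\end{equation}
For fixed large $s$, Lemma \ref{le:pot} shows that $\Lambda_s$ converges uniformly as $T\to\infty$. It also shows that $\E\Lambda_s$ stays between two positive constants.

\medskip
\underline{Step 2: Conclusion}. Step 1 applies to $|g|$ as well. For this coupling $\kappa_T=1$, so $G_s$ has probability at least $\frac12$ when $s$ is large. Taking expectations in \eqref{eq:dens}, for one such $s$, gives
\[
Z_T(|g|)\leq Ce^{\int_s^T\nu_u(|g|)du},\qquad Z_T(g)\geq c\,e^{\int_s^T\nu_u(g)du}.
\]
By Lemma \ref{le:vac}, $\kappa_T$ is bounded. Thus $\P_T(G_s^c)\leq\epsilon_s$. By \eqref{eq:dens}, the restriction of $\P_T$ to $\cF_s$ is then within $O(\epsilon_s)$ of $(\Lambda_s/\E\Lambda_s)\,\P$ in total variation. Letting $T\to\infty$ and then $s\to\infty$ proves the Cauchy property on each $\cF_t$.
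\end{proof}

Write $\E_\infty$ for the limiting expectation. By \eqref{eq:tail}, if $F=O(a)$ and $x\in K$, then $F(\sigma_{t,x}\varphi_t)$ is $O(a)$ in every $L^p(\P_T)$ with $p<\infty$, uniformly in $t$ and $T$. We use this from now on without comment.

\subsection{Accuracy of perturbation theory}
For finite $T$, let $V_t(\phi)=\log\E e^{V_T(\phi+\varphi_T-\varphi_t)}$ be the exact effective potential, and put
\[
q_t(x)=D(V_t-v_t)(\varphi_t)[k_t(x-\cdot)].
\]
The density process of $\P_T$ is $e^{V_t(\varphi_t)}/Z_T(g)$. By Girsanov's theorem, a process $\Psi_t(\varphi_t)$ has, under $\P_T$, the drift
\begin{equation}\label{eq:drift}
\cG\Psi_t+D\Psi_t[q_t].
\end{equation}
The local martingales that occur below are martingales, since for fixed $T$ the density is bounded and our functionals grow polynomially.

\begin{proposition}\label{pr:force}
For every $m$, uniformly in $x$ and $t_1\leq t\leq T<\infty$,
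\[
\big(\E_T\|\sigma_{t,x}q_t\|_m^2\big)^{1/2}\leq Ce^{-N\delta t}.
\]
\end{proposition}

\begin{proof}
We may take $m$ large. Let $\varrho_p(t)$ be the supremum of $\|D(V_t-v_t)(\varphi_t)[h]\|_{L^p(\P_T)}$ over the functions $h=(\nabla^ak)(e^t(x-\cdot))$, where $x\in\R^2$ and $\nabla^a$ is a real partial derivative of order at most $m+2$. By the Sobolev inequality, the $L^p$ norm of $\|\sigma_{t,x}q_t\|_m$ is at most $C\varrho_p(t)$ for $p=2,4$. Note also that
\begin{equation}\label{eq:mart}
DV_t(\varphi_t)[h]=\E_T\big[DV_T(\varphi_T)[h]\mid\cF_t\big].
\end{equation}

\medskip
\underline{Step 1: The a priori bound $\varrho_4\leq C$}. The term $Dv_t[h]$ is $O(e^{-\delta t})$ in $L^4$. If $t\geq T-1$, then \eqref{eq:mart} is bounded by $Ce^{(2-\delta)T}\|h\|_{L^1}\leq C$. If $t<T-1$, take $Y$ from Lemma \ref{le:gauss}(2). Gaussian integration by parts identifies \eqref{eq:mart} with $\E_T[Y\mid\cF_t]$, which is bounded in $L^4$ by Lemma \ref{le:dom}.

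\medskip
\underline{Step 2: A backward equation}. Differentiating \eqref{eq:pol} in a fixed direction $h$ gives $\cG(Dv_u[h])=D\cE_u[h]$. Using \eqref{eq:drift}, \eqref{eq:mart} and $v_T=V_T$, we get
\begin{equation}\label{eq:bsde}
D(V_t-v_t)(\varphi_t)[h]=\E_T\Big[\int_t^T\big(D\cE_u(\varphi_u)[h]+D^2v_u(\varphi_u)[h,q_u]\big)du\Bigm|\cF_t\Big].
\end{equation}
In the spatial integrals defining $\cE_u$ and $v_u$, only points $x'$ in a set of area $Ce^{-2t}$ contribute, and $\|\sigma_{u,x'}h\|_m\leq C$.

Let $X=[\sigma_{u,x'}\varphi_u]_m$ with $x'\in K$. Split according to whether $X\leq u$. By \eqref{eq:tail}, H\"older's inequality and Step 1,
\[
\big\|(1+X)^m\|\sigma_{u,x'}q_u\|_m\big\|_{L^2}\leq Cu^m\varrho_2(u)+Ce^{-cu^2}.
\]
Thus \eqref{eq:cauchy} and \eqref{eq:bsde} give
\[
e^{2t}\varrho_2(t)\leq Ce^{(2-N\delta)t}+C\int_t^Tu^me^{-\delta u}\,e^{2u}\varrho_2(u)\,du.
\]
The first term decreases in $t$ and $u^me^{-\delta u}$ is integrable. Gronwall's inequality therefore yields $\varrho_2(t)\leq Ce^{-N\delta t}$.
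\end{proof}

\subsection{Pointwise correlation functions}
The factor $e^{i\varphi(f)}$ is handled by an imaginary shift. For $T\leq\infty$, put
\[
h_t=\int_t^Tk_u*f\,du,\qquad E_t(\phi)=e^{i\phi(f)-\frac12h_t(f)},\qquad F^+=F(\cdot+ih_t),\qquad W_t=v_t^+-v_t,
\]
where $\phi(f)=\int\phi f$. Let $p(W)=\sum_{j\leq N+1}W^j/j!$, and define
\[
\cM_t(\Theta)=\E_T\big[(p(W_t)E_t\Theta^+)(\varphi_t)\big].
\]
For finite $T$ we have $\cM_T(\Theta)=\E_T[\Theta(\varphi_T)e^{i\varphi_T(f)}]$.

\begin{lemma}\label{le:comp}
Let $T\leq\infty$ and $\Theta_t=\prod_iF_{i,t}\circ\sigma_{t,x_i}$, with $x_i\in K$ and $F_{i,t}=O(a_i(t))$. Put $a=\prod_ia_i$. Then $|\cM_t(\Theta_t)|\leq Ca(t)$.

Suppose in addition that $\cG(F_{i,t}\circ\sigma_{t,x_i})=O(a_i(t)e^{-N\delta t})\circ\sigma_{t,x_i}$ on a finite interval $[s,s']\subset[t_1,T]$. Suppose also that $e^s|x_i-x_j|>2m+\rho$ for $i\neq j$, where $m$ is the index of these bounded families. Then
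\[
|\cM_{s'}(\Theta_{s'})-\cM_s(\Theta_s)|\leq C\int_s^{s'}a(t)e^{-N\delta t}dt.
\]
The constants do not depend on $T$, the times or the points.
\end{lemma}

\begin{proof}
First let $T<\infty$. The functions $h_t$ and $k_t*f$ are supported near $\mathrm{supp}\,f$, and each of their derivatives is $O(e^{-2t})$. By \eqref{eq:cauchy}, $W_t$ and $\cE_t^+-\cE_t$ have densities $O(e^{-(2+\delta)t})$ and $O(e^{-(2+N\delta)t})$ on a neighborhood of $\mathrm{supp}\,f$. So in every $L^j(\P_T)$ with $j<\infty$,
\[
W_t,\ \{W_t,W_t\}_t,\ Dv_t[k_t*f]=O(e^{-\delta t}),\qquad\cE_t^+-\cE_t=O(e^{-N\delta t}).
\]
As $|E_t(\varphi_t)|\leq1$, the first claim follows.

Let $\Psi=E\Theta^+$. Direct differentiation shows that $\cH(EF^+)=E(\cH F)^+$ for any $F$, and \eqref{eq:pol} gives $\cH(e^vF)=e^v(\cG F+(\nu+\cE)F)$. Hence
\begin{align*}
e^{-W}\cG(e^W\Psi)&=E(\cG\Theta)^++(\cE^+-\cE)\Psi,\\
\cG\Psi&=E(\cG\Theta-\{v,\Theta\}_t)^++E\{v,\Theta^+\}_t+i\Psi\,Dv[k_t*f].
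\end{align*}
The brackets between different factors of $\Theta$ vanish. By \eqref{eq:leib}, the first line is thus $O(ae^{-N\delta t})$ and the second is $O(a)$, in every $L^j$. The chain rule gives
\[
\cG(p(W)\Psi)=p'(W)e^{-W}\cG(e^W\Psi)+\frac{W^{N+1}}{(N+1)!}\cG\Psi-\frac{W^N}{2\,N!}\Psi\{W,W\}_t,
\]
which is $O(ae^{-N\delta t})$ in $L^1$. The same bound holds for $D(p(W)\Psi)[q_t]$, by \eqref{eq:cauchy}, H\"older's inequality and Proposition \ref{pr:force}. Integrating \eqref{eq:drift} proves the second claim.

Now keep $[s,s']$ fixed and let $T\to\infty$. By Lemma \ref{le:pot}, the operators in \eqref{eq:L} converge uniformly on bounded families. The hypotheses for $T=\infty$ therefore hold for all large finite $T$, with constants increased by at most $1$ in the finitely many norms used above. Finally, $\cM_t$ converges by Lemma \ref{le:pot}, Proposition \ref{pr:measure} and the uniform moment bounds. This proves the case $T=\infty$.
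\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(1)]
Let $M=\sum_i(\Delta_{B_i}+1)$ and take $N\delta>M+2$. Put $\Theta_t=\prod_iB^{(x_i)}_{i,t}\circ\sigma_{t,x_i}$. By Lemma \ref{le:field}(2), $\cM_T(\Theta_T)$ is the regularized correlation function. By Lemma \ref{le:field}(1) and \eqref{eq:approx}, Lemma \ref{le:comp} applies with $a(t)=e^{Mt}$. This gives
\[
|\cM_T(\Theta_T)-\cM_s(\Theta_s)|\leq Ce^{-(N\delta-M)s}\qquad\text{if }s\geq t_1\text{ and }e^s\min_{i\neq j}|x_i-x_j|>2m+\rho.
\]
For fixed $s$, the term $\cM_s(\Theta_s)$ converges as $T\to\infty$, uniformly in the points. This follows from Lemmas \ref{le:pot} and \ref{le:field} and Proposition \ref{pr:measure}. Hence the continuous functions $\cM_T(\Theta_T)$ are locally uniformly Cauchy.
\end{proof}

In the limit we obtain, for $T=\infty$ and the same $s$,
\begin{equation}\label{eq:corr}
\sg{\prod_i[B_i](x_i)\,e^{i\varphi(f)}}=\cM_s\Big(\prod_iB^{(x_i)}_{i,s}\circ\sigma_{s,x_i}\Big)+O(e^{-(N\delta-M)s}).
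\end{equation}
The constant does not depend on the distances between the points.

\section{The OPEs -- Proofs of Theorems \ref{th:main} and \ref{th:der}}\label{sec:proof}

We first transfer Proposition \ref{pr:formal} to the sine-Gordon measure, and then compute the leading coefficients for derivative fields.

\begin{proof}[Proof of Theorem \ref{th:main}(2) and (3)]
Work with $T=\infty$. Let $M'=\sum_j(\Delta_{B'_j}+1)$ and $M=\Delta_{\mathbf B}+n+M'$, and choose $N$ with $N\delta>D+M+2$. Let $\Theta_t=\prod_j(B'_j)^{(u_j)}_t\circ\sigma_{t,u_j}$ be the contribution of the spectators. Put $x_i=y+r\xi_i$ and $t_*=\tau+s_*$. Here $s_*$ is a constant so large that \eqref{eq:corr} applies at time $t_*$ for small $r$, and that $s_*\geq s_J$ whenever $|J|<N\delta$.

By \eqref{eq:corr}, the left side of \eqref{eq:ope} equals
\[
\cM_{t_*}\Big(\Theta_{t_*}\prod_iB^{(x_i)}_{i,t_*}\circ\sigma_{t_*,x_i}\Big)+O(r^{N\delta-M}).
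\]
Expand each $z_a(x_i)$ around $y$ by Taylor's formula. At time $t_*$, the coefficient of $z^J$ is $O(\tau^Cr^{|J|-\Delta_{\mathbf B}})$, both in \eqref{eq:prod} and in each term subtracted in Proposition \ref{pr:formal}. So the product over $i$ equals $F\circ\sigma_{t_*,y}$, where
\[
F=\sum_{|I|+\Delta_A\leq D}r^{|I|+\Delta_A-\Delta_{\mathbf B}}c^I_A\,z^I(y)A^{(y)}_{t_*}+R^{(y)}_{t_*}+O(\tau^Cr^{N\delta-\Delta_{\mathbf B}}).
\]
The last term contributes $O(\tau^Cr^{N\delta-M})$, by the first bound in Lemma \ref{le:comp}. By \eqref{eq:corr}, the sum contributes the sum in \eqref{eq:ope}, again with error $O(\tau^Cr^{N\delta-M})$. These errors are $O(r^{D+1})$.

It remains to bound the contribution of $R$. Choose $\eta\le1$ so that \eqref{eq:R} holds for all $|J|<N\delta$. Increase $t_1$, independently of $r$, so that $y$ and the $u_j$ are separated at time $t_1$. By \eqref{eq:approx}, Lemma \ref{le:comp} applies on $[t_1,t_*]$ with $a(t)=\tau^Cr^{D+\eta-\Delta_{\mathbf B}}e^{(D+\eta+M')t}$. Hence
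\[
\big|\cM_{t_*}\big(\Theta_{t_*}\,R^{(y)}_{t_*}\circ\sigma_{t_*,y}\big)\big|\leq Ca(t_1)+C\int_{t_1}^\infty a(t)e^{-N\delta t}dt\leq C\tau^Cr^{D+\eta-\Delta_{\mathbf B}}.
\]
Halving $\eta$ absorbs the logarithms and proves (2).

For (3), take $K$ to be a neighborhood of fixed width of the points and the supports. The area of $K$ entered only in Lemma \ref{le:vac} and Proposition \ref{pr:measure}. Afterwards we used these results only to bound $\kappa_T$ and to pass to the limit $T\to\infty$ in inequalities. If $g\geq0$, then $\kappa_T=1$. The constants in \eqref{eq:approx}, Lemma \ref{le:dom}, Proposition \ref{pr:force} and Lemma \ref{le:comp} then depend on $\Omega$ and $g$ only in the stated way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:der}]
\underline{Step 1: Counterterms}. Starting from neutral fields, a pair $(J,A)$ with $A$ charged has $|J|+\Delta_A\geq\delta+\beta/4\pi=2$. Equality holds only for $z^J=z_0$ and $A=e^{\pm i\sqrt\beta\varphi}$. For $B=\partial\varphi$ or $\bar\partial\varphi$ and $J\neq0$, the sum in \eqref{eq:field} can thus contain only $A=1$. This term vanishes because $S^J$ is odd in $\phi$. So there are no counterterms, and by induction $B^J_t=e^{(1-|J|)t}B^J_0$ for $T=\infty$.

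For $B=e^{\pm i\sqrt\beta\varphi}$, a counterterm has $J\neq0$ and $|J|+\Delta_A\leq2-\delta$. This is impossible if $\delta>1$. In general it forces $A$ to be neutral and $z^JA$ to contain at most one derivative. Rotation covariance excludes exactly one derivative, which leaves a polynomial in $g(x)$.

\medskip
\underline{Step 2: The form of the expansion}. Apply Theorem \ref{th:main} with $B_1=\partial\varphi$, $B_2\in\{\partial\varphi,\bar\partial\varphi\}$, $\xi=(w/r,0)$ and $D=2$. Let $X_1(\phi)=\partial\phi(x)$, and let $X_2(\phi)$ be $\partial\phi(y)$ or $\bar\partial\phi(y)$. On functions of $w$, the two derivatives together act as $\mathcal D=-\partial^2$ or $\mathcal D=-\partial\bar\partial$ respectively.

The terms with $J=0$ are read off from $\Phi^0_t\circ\sigma_{t,y}=X_1X_2+\mathcal D[\Gamma(e^tw)]$. They are $\mathcal D(\frac1{2\pi}\log r^{-1})+[B_1B_2]$.

The coefficients of $\partial\varphi$ and $\bar\partial\varphi$ vanish because $\Phi$ is even. By Step 1 and evenness, the terms with $J\neq0$ are therefore a multiple of $g[\cos]$ and multiples of $1$. In the latter, $n_J$ is even and $|J|\leq2$. So $z^J$ is $g^{2l}$ with $l\delta\leq1$, or it is $g^{2l-1}\partial g$ or $g^{2l-1}\bar\partial g$ with $2l\delta\leq1$. Rotation covariance fixes the dependence on $w/r$ as stated.

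If we take $D<2$ in Proposition \ref{pr:formal}, only $A=1$ occurs, and $\hat A=1$. By Step 1, $\hat\Phi$ does not depend on $\tau$. So the coefficients with $|J|<2$ are constant in $\tau$.

\medskip
\underline{Step 3: The first two orders}. Take $g$ constant on a large disc and $T$ finite, and integrate out a stationary field $\zeta$ with covariance $\Gamma_T=\int_0^Tk_t\,dt$. Up to field-independent constants, the $V^n_0$ are the Taylor coefficients in $g$ of $V_0(\phi)=\log\E e^{V_T(\phi+\zeta)}$, since both solve the same recursion. In the same way, the formal solution with terminal value $X_1X_2$ is at time $0$ the Taylor series of
\[
e^{-V_0}\,\E\big[(X_1X_2e^{V_T})(\cdot+\zeta)\big]=(X_1+DV_0[h_1])(X_2+DV_0[h_2])+X_1(h_2)+D^2V_0[h_1,h_2].
\]
Here $h_j(u)=X_j(\Gamma_T(\cdot-u))$, and we integrated by parts twice. For $t\geq\tau+s_J$ this formal solution is the product of those for $X_1$ and $X_2$. It therefore converges to $\Phi_t\circ\sigma_{t,y}$ as $T\to\infty$, locally uniformly in $w\neq0$.

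At $\phi=0$, the $X_j$ vanish. So do both charge components of $DV^1_0[h_j]$, because $\int h_j=0$. Only $D^2V_0[h_1,h_2]$ remains at orders $g$ and $g^2$. We have $V^1_0=g\int\cos(\sqrt\beta\phi)$, and up to a constant the neutral part of $V^2_0$ is
\[
\frac{g^2}4\iint d^2u\,d^2u'\,\big(e^{\beta\Gamma_T(u-u')}-1\big)\cos\big(\sqrt\beta(\phi(u)-\phi(u'))\big).
\]
The function $e^{\beta\Gamma_T(u)}-1$ is supported in $\{|u|\le\rho\}$ and bounded by $C|u|^{2\delta-4}$. By dominated convergence, as distributions on $\{w\neq0\}$,
\begin{equation}\label{eq:low}
\Phi_0^{z_0}(0)=\mathcal D\Xi_1,\qquad(\Phi_0^{z_0^2})_{\rm neutral}(0)=\mathcal D\Xi_2,\qquad\Xi_1=-\beta\,\Gamma*\Gamma,\quad\Xi_2=\frac\beta2\,\Gamma*\mathfrak m*\Gamma.
\end{equation}
Here the superscripts indicate the monomial $z^J$, and $\mathfrak m$ is the distribution
\[
\mathfrak m(h)=\frac12\int d^2u\,(e^{\beta\Gamma(u)}-1)\big(h(u)+h(-u)-2h(0)\big).
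\]

\medskip
\underline{Step 4: Matching coefficients}. By \eqref{eq:R} at $t=0$,
\begin{equation}\label{eq:match}
\Phi^J_0=\sum_{I\le J,\ |I|+\Delta_A\le2}r^{|I|+\Delta_A-2}c^I_AA^{J-I}_0+o(1)\qquad(r\to0).
\end{equation}
The distribution $-\Delta\Gamma$ is the Dirac mass at $0$ plus a test function. Hence $\Xi_1=-\frac\beta{8\pi}r^2\log r$ up to a smooth function. Up to an additive constant and $o(1)$, $\mathcal D\Xi_1$ is therefore $\frac\beta{16\pi}\frac{\bar w}w$ in the first case and $-\frac\beta{8\pi}\tau$ in the second. By \eqref{eq:match}, the coefficient of $g[\cos]$ has the same asymptotics. By Step 2 it is a polynomial in $\tau$, multiplied by $\bar w/w$ in the first case. This gives the cosine terms in \eqref{eq:d1} and \eqref{eq:d2}.

Now let $\delta\leq1$. The distribution $\Xi_2$ is radial, and $\Delta^2\Xi_2=\frac\beta2r^{2\delta-4}+O(r^{2\delta-2})$ for small $r>0$. Integrating this ordinary differential equation gives
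\[
\Xi_2=\frac{\beta\,r^{2\delta}}{32\,\delta^2(1-\delta)^2}\quad(\delta<1),\qquad\Xi_2=\frac\pi4r^2\log^2r\quad(\delta=1),
\]
up to a combination of $1,r^2,\log r,r^2\log r$ and a function whose second derivatives are $O(r^{2\delta})$. We have
\begin{align*}
-\partial^2r^{2\delta}&=\delta(1-\delta)\frac{r^{2\delta}}{w^2},&-\partial\bar\partial r^{2\delta}&=-\delta^2r^{2\delta-2},\\
-\partial^2(r^2\log^2r)&=\frac{\bar w}w\Big(\tau-\frac12\Big),&-\partial\bar\partial(r^2\log^2r)&=-\tau^2+O(\tau).
\end{align*}
In \eqref{eq:match} with $z^J=z_0^2$, the terms with $I\neq J$ are $O(1)$ in the first case and $O(\tau)$ in the second. The same is true of $\mathcal D$ applied to $1$, $r^2$ and $r^2\log r$. A term $\log r$ would produce a multiple of $w^{-2}$ in the first case, which \eqref{eq:match} excludes. Comparing \eqref{eq:low} with \eqref{eq:match} gives the stated $P_{1,1}$ and $P_{2,1}$. The last claim of the theorem follows from covariance under complex conjugation.
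\end{proof}

\appendix

\section{Two Gaussian estimates}

We prove here the two facts about the scale decomposition that were used in Section \ref{sec:sg}.

\begin{lemma}\label{le:gauss}
Let $\nabla^a$ be a real partial derivative and let $t\geq t_1$. The following hold with constants independent of $\Omega$.
\begin{enumerate}
\item If $|a|\geq1$, then $\E(\nabla^a\varphi_t(x))^2\leq C_ae^{2|a|t}$ wherever \eqref{eq:cov} holds.
\item For $h=(\nabla^ak)(e^t(x-\cdot))$ there is a Gaussian variable $Y$, linear in $\varphi_{t+1}-\varphi_t$, such that $\E Y^2\leq C_a$ and $\E[Y\varphi_{t+1}]=h$ on $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the Dirichlet principle, $G_\Omega\leq\frac1{2\pi}\log|x-y|^{-1}$ as quadratic forms on test functions of integral zero. Apply this to $\nabla^a$ of a radial mollifier centered at $x$. The mean value property gives $\nabla^a_x\nabla^a_yG^{\rm reg}_\Omega(x,y)|_{y=x}\leq0$, and the claim follows from \eqref{eq:cov}.

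(2) After rescaling by $\sigma_{t,x}$, the restriction of $\varphi_{t+1}-\varphi_t$ to $K$ has the law of a restriction of the stationary field with spectral density $\int_0^1e^{-2u}\chi(e^{-u}|p|)\,du$. By monotonicity, this density is at least $e^{-2}\chi(|p|)$. So the squared Cameron--Martin norm of $\nabla^ak$ for this field is at most $C\int|p|^{2|a|}\chi(|p|)\,d^2p<\infty$. Take the corresponding Gaussian variable and project it onto the closed span of the restricted field.
\end{proof}

\section{Agreement with the usual construction for $\beta<4\pi$}\label{app:agree}

In \cite{KVW}, the variable $\wk{e^{i\alpha\varphi}}(h)$ is defined for $\alpha^2<4\pi$ as the $L^2$ limit of
\[
\int d^2x\,h(x)\,e^{\alpha^2c/2}\epsilon^{-\alpha^2/4\pi}e^{i\alpha(\vartheta_\epsilon*\varphi)(x)},\qquad c=\frac1{2\pi}\iint d^2u\,d^2u'\,\vartheta(u)\vartheta(u')\log|u-u'|^{-1},
\]
where $\vartheta$ is a radial mollifier. Since $\gamma(0)=0$, the variance of $\vartheta_\epsilon*(\varphi-\varphi_T)(x)$ is $\frac1{2\pi}(\log\epsilon^{-1}-T)+c+o(1)$ as $\epsilon\to0$, for large $T$. Hence
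\[
\E\big[\wk{e^{i\alpha\varphi}}(h)\mid\cF_T\big]=\int d^2x\,h(x)\,\wk{e^{i\alpha\varphi}}_T(x).
\]
For $\alpha=\pm\sqrt\beta$, the variable $\wk{e^{i\alpha\varphi}}(h)$ has all exponential moments \cite[proof of Lemma 4.1]{KVW}. By martingale convergence and Jensen's inequality, these conditional expectations and the weights $e^{V_T(\varphi_T)}$ converge in every $L^p(\P)$, $p<\infty$, to their counterparts in \cite{KVW}. So do the smeared derivative fields. The smeared correlation functions therefore agree. By the locally uniform convergence in Theorem \ref{th:main}(1), their continuous kernels agree at distinct points.

\end{document}
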